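# CHARACTERISTIC CLASSES OF FIBRATIONS BY COADJOINT ORBITS

Claude

*Autonomous unpublished manuscript*

**CONTENTS**

0\. Introduction

List of open problems

1. The Multiplication Table of a Fibration and its Characteristic Classes
2. Derivations and Free Orbits of the Weyl Group
3. Cohomology of the Symplectomorphism Group of a Coadjoint Orbit, with Application to Rigidity
4. Homogeneous Spaces of Nonzero Euler Characteristic
5. Counterexamples: Small Primes and Spheres

## 0. Introduction

**0.1.** A bundle of coadjoint orbits remembers the characteristic classes of the principal bundle it came from, even when its symplectic form is forgotten. They can be read off from the cup product of the total space.

Reznikov [Re, Theorem 1.4] proved that $PSU(n+1)\to \mathrm{Sympl}(\mathbb CP^n)$ is injective in real homology. He conjectured the same for every compact simple group and every coadjoint orbit. We prove this conjecture. The result holds for classifying spaces, for homotopy equivalences in place of symplectomorphisms, and integrally away from a few explicit primes.

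**0.2.** Throughout, $G$ is a compact connected semisimple Lie group of rank $r$, with maximal torus $T$, roots $\Phi$ and Weyl group $W$. Let $h$ be the product of the Coxeter numbers of its simple factors. Let $\beta$ be the product of the primes that are *bad* for some factor. The bad primes are:

- none in type $A$;
- $2$ in types $B,C,D$;
- $2,3$ in types $G_2,F_4,E_6,E_7$;
- $2,3,5$ in type $E_8$.

The other primes are *good*. Every bad prime divides $h$, and so does every prime dividing the order of the centre of the universal cover of $G$. We write $\mathrm{aut}(M)$ for the identity component of the monoid of self-homotopy equivalences of $M$.

Chapter 1 defines the characteristic classes and reduces their completeness to a question on derivations. Chapter 2 answers that question by evaluating a derivation on one free orbit of $W$. In Chapter 3 we obtain

**Theorem (3.1).** *Let $M$ be a coadjoint orbit on which $G$ acts with finite kernel. Let $\mathcal G$ be one of $\mathrm{Ham}(M)$, $\mathrm{Diff}_0(M)$, $\mathrm{Homeo}_0(M)$, $\mathrm{aut}(M)$.*

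*(a) The map $H^*(B\mathcal G;\mathbb Z[1/h])\to H^*(BG;\mathbb Z[1/h])$ is onto.*

*(b) If $G$ is simply connected and $\widetilde{\mathcal G}$ is the universal cover of $\mathcal G$, then $H^*(B\widetilde{\mathcal G};\mathbb Z[1/\beta])\to H^*(BG;\mathbb Z[1/\beta])$ is onto.*

For simple $G$ every nonzero orbit qualifies. For $SU(n)$, part (b) holds over $\mathbb Z$.

**Corollary (3.2)** (Reznikov's conjecture). *In this situation $G\to \mathrm{Sympl}(M)$ is injective on rational homology and on rational homotopy groups. In particular, $\sum_i b_i(\mathrm{Sympl}(M))\ge 2^r$.*

Kędra [Ke] conjectured, more generally, that $H^*(B\mathrm{Homeo}_0(M);\mathbb R)\to H^*(BG;\mathbb R)$ is onto for every effective transitive action. In Chapter 4 we prove

**Theorem (4.1).** *Let $G$ be simple and act transitively on a manifold $M$ of positive dimension with $\chi(M)\ne0$. Then $H^*(B\mathrm{Homeo}_0(M);\mathbb R)\to H^*(BG;\mathbb R)$ is onto.*

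Chapter 5 shows that the obvious strengthenings are false. One cannot replace $h$ by $\beta$ in 3.1(a), or $\beta$ by $1$ in 3.1(b). Corollary 3.2 can fail modulo $2$. Kędra's conjecture fails without a hypothesis such as $\chi(M)\neq0$.

**0.3. Earlier work.** Over $\mathbb Q$, Kędra and McDuff [KM] settled all orbits of $SU(n)$. Generic orbits of semisimple groups were treated in [GKT] and [Ke]; the latter also settles cohomological degree four for all orbits. It is shown in [GKT] that Reznikov's own classes do not suffice in general. For an arbitrary monotone orbit $G/L$, Chow [Ch] used Floer theory to bound the dimension of the kernel on rational homotopy by the semisimple rank of $L$. Corollary 3.2 makes this kernel zero. For $\mathbb CP^n$ there is a $K$-theoretic refinement in [SaS]. For $G\to\mathrm{aut}(M)$ with $M=G/T$ or a homogeneous space of rank one, see [Ku] and [HL].

Several ingredients are borrowed. Our classes imitate Grothendieck's definition of Chern classes. The link between derivations and degeneration of the Serre spectral sequence is due to Meier [Me]. The degeneration itself was known rationally [Bl], [ST], and modulo primes not dividing $|W|$ [ST]. The idea of excluding derivations of negative degree by dropping the top relation appears in [PP]; compare [ST] and [Br]. The commutation argument in 4.3 is Harrison's [Ha]. The new step is Lemma 2.1, which handles derivations that send the relations to nonzero constants.

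## List of open problems

1. Let $G$ be simply connected and $p$ a bad prime. Is $G\to\widetilde{\mathrm{Ham}}(M)$ injective in homology modulo $p$? By 5.3, the corresponding statement for classifying spaces can fail.
2. Determine the image of the map in Theorem 4.1 when $G$ is not simple and $M$ is not a coadjoint orbit.

## 1. The Multiplication Table of a Fibration and its Characteristic Classes

**1.1.** Let $L\supset T$ be a closed connected subgroup of $G$, and put $M=G/L$. We use a coefficient ring $\Lambda$ in one of two situations:

- (I) $\Lambda=\mathbb R$;
- (II) $G$ is simply connected, $M$ is a coadjoint orbit, and $\Lambda=\mathbb Z[1/N]$ with $\beta\mid N$.

A *residue field* is a quotient $k$ of $\Lambda$ by a maximal ideal. Put
$$B=H^*(BG;\Lambda)\subset A=H^*(BL;\Lambda)\subset S=H^*(BT;\Lambda),\qquad F=H^*(M;\Lambda).$$
An element of degree $2d$ has *weight* $d$. A subscript $d$ denotes the part of weight $d$, and a subscript $+$ the part of positive weight. We use the following facts from [B1], [B2].

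All four rings are free over $\Lambda$ and lie in even degrees. The ring $B$ is polynomial on generators $f_1,\dots,f_r$, whose weights are the degrees $2\le d_1\le\dots\le d_r$ of $W$. Their suspensions generate $H^*(G;\Lambda)$. The ring $S$ is free over $A$, the ring $A$ is free over $B$, and $F=A/B_+A$. The rank of $S$ over $B$ is $|W|$. These statements persist over a residue field $k$, and $A\otimes k$ is a polynomial ring. In case (I), $B=S^W$ and $A=S^{W_L}$, where $W_L$ is the Weyl group of $L$.

**Definition (1.1).** A *special derivation of weight $d\ge1$* over $k$ is a nonzero $k$-linear derivation $\theta:A\otimes k\to F\otimes k$ which lowers weights by $d$ and satisfies $\theta(B)\subset k\cdot1$.

**1.2.** Let $M\to E\to Y$ be a fibration over a simply connected CW complex.

**Lemma (1.2).** *The restriction $H^*(E;\Lambda)\to F$ is onto under either of the following hypotheses.*

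*(i) Over every residue field, no special derivation vanishes on $B$.*

*(ii) $Y$ is 2-connected, no residue field has a special derivation of weight $\ge2$, and some residue field has none of weight $1$.*

*Proof.* Suppose the Serre spectral sequence has a first nonzero differential. It restricts to a nonzero derivation $F\to H^m(Y;\Lambda)\otimes F$. Since $F$ is even, $m=2d+1$. The matrix entries of this map generate a nonzero finitely generated submodule $Q\subset H^m(Y;\Lambda)$.

Choose a surjection of $Q$ onto a residue field $k$. It yields a nonzero derivation of $F\otimes k$ lowering weights by $d$. Its composition with $A\to F$ is a special derivation vanishing on $B$. This contradicts (i), and also (ii) unless $d=1$.

If $d=1$ and $Y$ is 2-connected, then $H^3(Y;\Lambda)=\mathrm{Hom}(H_3(Y),\Lambda)$ is torsion-free. So $Q$ is free and $k$ may be any residue field. This again contradicts (ii). ∎

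**1.3.** Assume $H^*(E;\Lambda)\to F$ is onto. Choose a homogeneous basis $e_0=1,e_1,e_2,\dots$ of $F$, and homogeneous lifts $\tilde e_i\in H^*(E;\Lambda)$ with $\tilde e_0=1$. By the Leray–Hirsch theorem the lifts form a basis over $H^*(Y;\Lambda)$, so
$$\tilde e_i\tilde e_j=\sum_l c_{ij}^l\,\tilde e_l,\qquad c_{ij}^l\in H^*(Y;\Lambda).$$
The coefficients $c_{ij}^l$ are our characteristic classes.

**Proposition (1.3).** *Let $g:BG\to Y$ pull $E$ back to $BL\to BG$. Suppose $g^*:H^*(Y;\Lambda)\to B$ is not onto. Then over some residue field there is a special derivation $\theta$ of weight $d\geq2$ which is nonzero on $B$ and vanishes on the image of $H^*(E;\Lambda)\to A$.*

*Proof.* Let $B'$ be the image of $g^*$, and let $d$ be the least weight with $B'_d\ne B_d$. Then $d\ge2$, since $B_1=0$. Choose a surjection $u$ of $B_d/B'_d$ onto a residue field $k$, and regard $u$ as a functional on $B$ which is zero in the other weights. By minimality of $d$, it kills $B_+^2$. Hence
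$$\varphi:B\to k[\varepsilon]/(\varepsilon^2),\qquad \varphi(f)=f(0)+\varepsilon u(f),$$
is a ring homomorphism. It kills $B'_+$.

The images $a_i\in A$ of the $\tilde e_i$ form a $B$-basis of $A$, with structure constants $g^*c_{ij}^l\in B'$. The map $\varphi$ sends these to the structure constants of $F\otimes k$. Therefore
$$\sum b_ia_i\mapsto\sum\varphi(b_i)e_i$$
is a ring homomorphism $A\to F\otimes k[\varepsilon]/(\varepsilon^2)$. Its coefficient of $\varepsilon$ is a derivation $\theta$ with $\theta|_B=u$. A class coming from $E$ has all $b_i\in B'$, so $\theta$ kills it. ∎

## 2. Derivations and Free Orbits of the Weyl Group

**2.1.** In 2.1–2.3 the group $G$ is simple and simply connected, so that $h=d_r$. We extend scalars to the algebraic closure $k$ of a residue field. Its characteristic $p$ is zero or good. Thus $S$ is the ring of polynomial functions on $\mathfrak t=\mathrm{Hom}(X,k)$, where $X$ is the weight lattice. Call $v\in\mathfrak t$ *free* if its stabilizer in $W$ is trivial.

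**Lemma (2.1).** *Let $\theta$ be a special derivation of weight $d$. Let $v$ be a free point with $f_j(v)=0$ whenever $d_j<h-d$. Then there are a homogeneous derivation $D:A\to A$ lifting $\theta$ and a vector $\xi\ne0$ in $\mathfrak t$ such that*
$$(Da)(wv)=(\partial_{w\xi}a)(wv)\qquad\text{for all }a\in A,\ w\in W.\tag{2.1}$$
*If moreover $f_j(v)=0$ for $d_j=h-d$, then $(\partial_\xi f_i)(v)=\theta(f_i)$ for all $i$.*

*Proof.* Since $A$ is polynomial, we obtain $D$ by lifting the images of its generators. Write
$$Df_i=\theta(f_i)+\sum_j f_ja_{ij},\qquad a_{ij}\in A\ \text{ of weight } d_i-d-d_j .$$
If $f_j(v)\neq0$, this weight is at most $0$, so $a_{ij}$ is a constant. Hence each $Df_i$ is constant on the orbit $Wv$. Under the additional hypothesis the weight is negative, and the constant value of $Df_i$ is $\theta(f_i)$.

Let $\mathfrak m\subset B$ be the ideal of $v$. The algebra $S/\mathfrak mS$ has dimension $|W|$ and maps onto the algebra of functions on $Wv$. So the two algebras coincide, and the covectors $df_i(v)$ form a basis. Since $S$ is free over $A$, the algebra $A/\mathfrak mA$ embeds in $S/\mathfrak mS$. It is therefore a product of copies of $k$.

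Define $\xi$ by $(\partial_\xi f_i)(v)=(Df_i)(v)$ for all $i$. Both sides of (2.1) are derivations of $A$ at the point $wv$. They agree on $B$, because $f_i$ is invariant and $Df_i$ is constant on $Wv$. Their difference is thus a point derivation of $A/\mathfrak mA$, and so is zero. This proves (2.1).

Suppose $\xi=0$. Then $Da\in\mathfrak mA$ for every homogeneous $a$. Expand $Da$ in a homogeneous $B$-basis of $A$. The coefficients are homogeneous and vanish at $v$, so those of weight zero are zero. Hence $Da\in B_+A$ and $\theta=0$, a contradiction. ∎

**2.2.** We need two standard facts. First, if $p$ is good and $\Phi'\subset\Phi$ is any subset, then $\mathbb Z\Phi/\mathbb Z\Phi'$ has no $p$-torsion [SS, I.4]. Second, let $c$ be a Coxeter element and $\zeta=e^{2\pi i/h}$. Then $\zeta$ is a simple eigenvalue of $c$ on $\mathrm{Hom}(X,\mathbb C)$, and no root vanishes on the eigenvector [Bou, V.6].

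**Lemma (2.2).** *(i) If $p=0$ or $p\nmid h$, there is a free point $v$ with $f_j(v)=0$ for $d_j<h$.*

*(ii) If $p\mid h$ and $r\ge2$, there is a free point $v$ with $f_j(v)=0$ for $d_j<h-2$.*

*Proof.* For $SU(n)$ we have $h=n$ and $\mathfrak t=\{x\in k^n:\sum x_i=0\}$. Take for $v$ the roots of $t^n-1$ in case (i), and of $t^n-t$ in case (ii). These roots are distinct and have sum zero. In all other types $p\ne2$.

The remaining cases of (ii) are $B_n,C_n$ with $p\mid n$, and $D_n$ with $p\mid n-1$. Here $B$ is generated by the elementary symmetric functions of the $x_i^2$, together with $x_1\cdots x_n$ in type $D$. Let the $v_i^2$ be the roots of $y^n-y-1$ in types $B,C$, and of $y(y^{n-1}-y-1)$ in type $D$. These roots are distinct. In types $B,C$ none is zero, and in type $D$ exactly one is. So $v$ is free, and the required vanishing is read off from the coefficients.

For (i) with $p=0$, take the eigenvector of $c$. The identity $f_j(v)=f_j(cv)=\zeta^{d_j}f_j(v)$ gives the vanishing.

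Now let $p\nmid h$ be odd. Let $O\subset\mathbb Q(\zeta)$ be the local ring of a prime over $p$. Since $h$ is invertible in $O$, the module $X\otimes O$ is the direct sum of the eigenspaces of $c$. Let $\tilde v$ generate the $\zeta$-eigenspace in $\mathrm{Hom}(X,O)$. It maps one eigenspace $X_0\subset X\otimes O$ isomorphically onto $O$ and kills the others. Let $v\in\mathfrak t$ be its reduction. As $\zeta$ still has order $h$ in $k$, we get $f_j(v)=0$ for $d_j<h$.

Let $\alpha$ be a root, and let $X'\subset X$ be generated by its $c$-orbit. The quotient $X/X'$ has no $p$-torsion, because $p$ is good and prime to $[X:\mathbb Z\Phi]$. Hence $X'\otimes O$ is a saturated $c$-stable submodule. It meets $X_0$ nontrivially, since $\alpha(\tilde v)\ne0$, and so it contains $X_0$. Thus $v$ is nonzero on $X'$. Since $v$ is an eigenvector of $c$, this gives $\alpha(v)\ne0$.

Over $\mathbb Z_{(p)}$, the Jacobian $J$ of $f_1,\dots,f_r$ equals $\gamma\prod_{\alpha>0}\alpha$ with $\gamma\in\mathbb Q$. The group $W$ acts faithfully modulo the odd prime $p$, and $S$ has rank $|W|$ over $B$. So the extension of their fraction fields is Galois, and $J\not\equiv0$ modulo $p$. The roots are nonzero modulo $p$, so $\gamma$ is a unit and $J(v)\ne0$. An element of $W$ fixing $v$ then fixes the basis $df_i(v)$, and is the identity. ∎

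**2.3.** We come to the main algebraic statement.

**Theorem (2.3).** *(i) If $p=0$ or $p\nmid h$, no special derivation vanishes on $B$. In particular, there is none of weight $1$.*

*(ii) If $M$ is a nonzero coadjoint orbit, there is no special derivation of weight $d\ge2$.*

*Proof.* (i) Take $v$ from Lemma 2.2(i). If $\theta(B)=0$, Lemma 2.1 gives $(\partial_\xi f_i)(v)=0$ for all $i$. Then $\xi=0$, a contradiction. A special derivation of weight $1$ vanishes on $B$, because $B_1=0$.

(ii) If $r=1$, then $A$ is generated in weight $1$ and there is nothing to prove. Otherwise Lemma 2.2 supplies a point $v$ to which Lemma 2.1 applies.

For a suitable choice of simple roots, some fundamental weight $\omega_i$ is a character of $L$, so $\omega_i\in A_1$. As $d\ge2$, we have $D\omega_i=0$. Formula (2.1) now reads
$$\omega_i(w\xi)=0\qquad\text{for all }w\in W.$$
Since $\alpha_i=\omega_i-s_i\omega_i$, all roots in $W\alpha_i$ vanish on $\xi$. These roots generate a subgroup of finite index in $\mathbb Z\Phi$, and the index is prime to $p$ when $p>0$. So every root vanishes on $\xi$.

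As $\xi\ne0$, the characteristic $p$ must divide $[X:\mathbb Z\Phi]$. For good $p$ this means that $G=SU(n)$, $p\mid n$ and $\xi=(\gamma,\dots,\gamma)$ with $\gamma\ne0$. In this case $v$ consists of the roots of $P(t)=t^n-t$, and $P(t-\varepsilon\gamma)=P(t)+\varepsilon\gamma$ modulo $\varepsilon^2$. The last assertion of Lemma 2.1 applies, and gives $\theta(c_n)=\pm\gamma\neq0$ for the top Chern class $c_n$. Hence $d=n$. But $A$ is generated by Chern classes of weight less than $n$, so $\theta=0$. ∎

**Corollary (2.4).** *Let $G$ be simply connected and semisimple, acting with finite kernel on a coadjoint orbit. In good characteristic $p$ there is no special derivation of weight $\ge2$. If $p\nmid h$, there is none at all.*

*Proof.* The orbit is a product of nonzero orbits of the simple factors. Accordingly $A=\bigotimes A^{(i)}$, and likewise for $B$ and $F$. A special derivation of weight $d$ is nonzero on some $A^{(i)}$. Expand its values in a homogeneous basis of $\bigotimes_{j\ne i}F^{(j)}$. A nonzero coefficient is a special derivation $A^{(i)}\to F^{(i)}$ of weight at least $d$. Now apply Theorem 2.3. ∎

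## 3. Cohomology of the Symplectomorphism Group of a Coadjoint Orbit, with Application to Rigidity

**3.1. Proof of Theorem 3.1.** Passing to the universal cover of $G$ does not change $H^*(BG;\mathbb Z[1/h])$. So in both parts we may take $G$ simply connected.

For (a), let $Y=B\mathcal G$ and $\Lambda=\mathbb Z[1/h]$. For (b), let $\Lambda=\mathbb Z[1/\beta]$ and let $Y=B\widetilde{\mathcal G}$, the 2-connected cover of $B\mathcal G$. In either case $Y$ carries the tautological fibration with fibre $M$. Its pullback to $BG$ is $BL\to BG$.

By Corollary 2.4, hypothesis (i) of Lemma 1.2 holds in case (a), and hypothesis (ii) holds in case (b). So Proposition 1.3 applies. There is no special derivation of weight $\ge2$ over any residue field. Hence $H^*(Y;\Lambda)\to H^*(BG;\Lambda)$ is onto. ∎

**3.2. Proof of Corollary 3.2.** The suspensions of the $f_i$ generate $H^*(G;\mathbb Z[1/h])$, and suspension is natural. So by 3.1(a) the map
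$$H^*(\mathcal G;\mathbb Z[1/h])\to H^*(G;\mathbb Z[1/h])$$
is onto. In particular $G\to\mathcal G$ is injective in rational homology. The rational Hurewicz map of $G$ is injective, which gives the statement on homotopy groups. Finally, $M$ is simply connected, so $\mathrm{Ham}(M)$ is the identity component of $\mathrm{Sympl}(M)$. Also $\dim H^*(G;\mathbb Q)=2^r$. ∎

**3.3.** Reznikov's rigidity theorem for projective bundles [Re, 1.5] has the following counterpart for all orbits.

**Theorem (3.3).** *Let $G$ and $M$ be as in Theorem 3.1, and let $P_1,P_2$ be principal $G$-bundles over a CW complex $Z$. Suppose the associated $M$-bundles are isomorphic as Hamiltonian bundles, or merely have homotopic classifying maps to $B\mathrm{aut}(M)$. Then $P_1$ and $P_2$ have the same characteristic classes in $H^*(Z;\mathbb Z[1/h])$.*

*Proof.* By 3.1(a), every such class comes from $B\mathrm{aut}(M)$. ∎

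## 4. Homogeneous Spaces of Nonzero Euler Characteristic

**4.1.** This chapter proves Theorem 4.1. Write $M=G/L$. By the Hopf–Samelson theorem, $\chi(M)\ne0$ means that $L$ has maximal rank.

We may assume $L$ connected. Indeed, $M'=G/L^0$ is the universal cover of $M$, and it is a finite cover. Consider the homeomorphisms of $M'$ lying over elements of $\mathrm{Homeo}_0(M)$. The identity component $\mathcal G'$ of this group is a finite cover of $\mathrm{Homeo}_0(M)$, so the two classifying spaces have the same real cohomology. The action on $M'$ factors as $G\to\mathcal G'\to\mathrm{Homeo}_0(M')$. Hence the theorem for $M'$ implies it for $M$.

**4.2.** Take $\Lambda=\mathbb R$ and $Y=B\mathrm{Homeo}_0(M)$. The vertical tangent microbundle of the universal bundle $E\to Y$ has real Pontryagin classes, by Novikov's theorem (see [KS]). They pull back to the Pontryagin classes of the $L$-module $\mathfrak g/\mathfrak l$. Let $\Psi$ be the set of roots of $G$ which are not roots of $L$. Then for even $d$, the polynomial $\sum_{\alpha\in\Psi}\alpha^d$ lies in the image of $H^*(E;\mathbb R)\to A$.

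Suppose the theorem fails. By Theorem 2.3(i), Lemma 1.2 and Proposition 1.3, there is a special derivation $\theta$ which is nonzero on $B$ and kills these polynomials. Its weight $d$ is one of the $d_i$, since $\theta$ kills $B_+^2$.

Let $\rho:S\to B$ be the average over $W$. For $a\in A_d$, the element $Da$ of Lemma 2.1 is the constant $\theta(a)$. Averaging (2.1) over $W$ gives
$$\theta(a)=(\partial_\xi\rho a)(v)=\theta(\rho a).$$

From now on $\mathfrak t$ is the real Cartan subalgebra, identified with its dual by an invariant metric. Give $S$ the positive definite, $W$-invariant product $\langle f,g\rangle=(f(\partial)g)(0)$. Let $U\in B_d$ represent the functional $\theta|_{B_d}$. Then $U\neq0$, and $\langle U,a\rangle=\theta(a)$ for all $a\in A_d$. Since $\langle U,\alpha^d\rangle=d!\,U(\alpha)$, we obtain
$$U\perp A_+^2,\tag{4.1}$$
$$\sum_{\alpha\in\Psi}U(\alpha)=0\quad\text{if $d$ is even}.\tag{4.2}$$
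We shall deduce that $U=0$. If $d=2$, then $U$ is a multiple of $|x|^2$, and (4.2) suffices. Let $d\ge3$.

**4.3. The case of reducible $W_L$.** Here there is a nontrivial orthogonal splitting $\mathfrak t=\mathfrak t_1\oplus\mathfrak t_2$, and $W_L$ is a product of groups acting on the two summands. By (4.1), $U$ is the sum of a function on $\mathfrak t_1$ and a function on $\mathfrak t_2$. So its Hessian at each point commutes with the projection onto $\mathfrak t_1$. By invariance, it commutes with all $W$-conjugates of that projection.

Let $P,Q$ be two such conjugates, and let $\tau$ be the third derivative of $U$ at any point. Each of $P,Q$ can be moved from one argument of $\tau$ to any other. Therefore
$$\tau(PQa,b,c)=\tau(a,Pb,Qc)=\tau(QPa,b,c).$$
For $z=[P,Q]a$, the homogeneous polynomial $\partial_zU$ thus has zero Hessian. Its degree is at least $2$, so $\partial_zU=0$. The vectors $z$ with $\partial_zU=0$ form a proper $W$-stable subspace, which is zero. Hence $P$ and $Q$ commute.

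The joint eigenspaces of all these projections number at least two. They are permuted transitively by $W$, since $\mathfrak t$ is irreducible. Some reflection $s$ moves one of them, say $V$. Then the rank one operator $1-s$ is injective on $V$, so all the joint eigenspaces are lines. In the corresponding orthonormal coordinates the Hessian is diagonal, and $U=\sum\gamma_ix_i^d$. On the other hand, (4.1) gives
$$\langle\Delta U,\Delta U\rangle=\langle U,|x|^2\Delta U\rangle=0.$$
So $U$ is harmonic, and all $\gamma_i$ vanish.

**4.4. The case of irreducible $W_L$.** Now $L$ is simple. By Borel and de Siebenthal [BdS], the pair $(G,L)$ has one of the types
$$(B_n,D_n),\ (F_4,B_4),\ (F_4,D_4),\ (G_2,A_2),\ (E_7,A_7),\ (E_8,A_8),\ (E_8,D_8).$$
In each case all the $d_i$ are even, and $\Psi$ lies in a single $W$-orbit. By (4.2), $U$ vanishes on that orbit. We use standard coordinates $x_i$ and put $p_m=\sum x_i^m$. Congruences are modulo $A_+^2$.

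*The first three pairs.* Here $W\supset W(B_n)\supset W_L$, with $n=4$ for $F_4$, and $U$ vanishes on the short roots $\pm x_i$. Thus $U\perp p_d$. The $W(B_n)$-invariants lie in $A$ and are generated by the even power sums. By (4.1), $U$ is orthogonal to all of them, including itself.

*The pair $(G_2,A_2)$.* Here $d=6$, while $A$ is generated in weights $2$ and $3$. So $U\in A_+^2$, and $U=0$.

*The pairs $(E_7,A_7)$ and $(E_8,A_8)$.* The polynomial $U$ vanishes on all roots. For $n=8$ or $9$ respectively,
$$\sum_{i,j=1}^n(x_i-x_j)^d\equiv2n\,p_d .$$
So $U\perp p_d$. The power sums generate $A$, hence $U=0$.

*The pair $(E_8,D_8)$.* Again $U$ vanishes on all roots, and
$$\sum_{i<j}\big((x_i+x_j)^d+(x_i-x_j)^d\big)\equiv(16-2^{d-1})\,p_d .$$
As $d$ is even, the coefficient is nonzero, and $U\perp p_d$. The only other generator of $A$ is $x_1\cdots x_8$, which is orthogonal to $A_+^2$ and to the power sums. So $U$ is a multiple of $x_1\cdots x_8$. But $U$ vanishes at the root $(\frac12,\dots,\frac12)$, so $U=0$.

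This completes the proof of Theorem 4.1. ∎

## 5. Counterexamples: Small Primes and Spheres

**5.1. Theorem 3.1(a) can fail at a good prime dividing $h$.** Let $G=PSp(n)$ act on its orbit $\mathbb CP^{2n-1}$, and let $p$ be an odd prime dividing $n$. The action factors through $PU(2n)$.

Pull a class in $H^4(BPU(2n);\mathbb F_p)$ back to $BU(2n)$. It has the form $xc_2+yc_1^2$, and is unchanged by tensoring with a line bundle. If that line bundle has Chern class $t$, then modulo $p$ tensoring fixes $c_1$ and sends $c_2$ to $c_2-c_1t$. Hence $x=0$, and the class vanishes on $BSp(n)$. So the map $H^4(B\mathcal G;\mathbb F_p)\to H^4(BG;\mathbb F_p)=\mathbb F_p$ is zero.

**5.2. Corollary 3.2 can fail modulo 2.** Take $G=PSp(2)=SO(5)$, acting effectively on $\mathbb CP^3$. The image of $\pi_1(G)=\mathbb Z/2$ in $\pi_1(PU(4))=\mathbb Z/4$ consists of even elements. So the map $H_1(G;\mathbb F_2)\to H_1(\mathrm{Sympl}(\mathbb CP^3);\mathbb F_2)$ is zero.

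**5.3. Theorem 3.1(b) can fail at a bad prime.** The action of $\mathrm{Spin}(9)$ on its orbit $SO(9)/U(4)=SO(10)/U(5)$ extends to a Hamiltonian action of $\mathrm{Spin}(10)$. By Quillen [Q], $H^*(B\mathrm{Spin}(9);\mathbb F_2)$ is polynomial on generators of degrees $4,6,7,8,16$. The ring $H^*(B\mathrm{Spin}(10);\mathbb F_2)$ is generated by classes of degree at most $10$ and one class of degree $32$. So the generator of degree $16$ does not come from $B\mathrm{Spin}(10)$, and hence does not come from $B\widetilde{\mathcal G}$.

**5.4. The hypotheses of Theorem 4.1.** The effective transitive action of $SU(4)$ on $S^7$ factors through $SO(8)$. Since $H^6(BSO(8);\mathbb R)=0$, the class $c_3$ does not come from $B\mathrm{Homeo}_0(S^7)$. This disproves Kędra's conjecture as stated, and shows that $\chi(M)\ne0$ cannot be dropped.

Nor can homeomorphisms be replaced by homotopy equivalences. The monoid $\mathrm{aut}(S^4)$ is rationally a 7-sphere, so $\pi_3(SO(5))\otimes\mathbb Q$ dies in it.
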